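\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theor}{Theorem}[section]
\newtheorem{predl}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newcommand{\Qb}{\overline{\mathbf Q}}
\newcommand{\C}{\mathbf C}
\newcommand{\Pp}{\mathbf P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\om}{\omega}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}

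\begin{document}
\begin{center}
{\Large\bf Isomonodromic deformations and\\[2mm] the $p$-curvature conjecture in rank two.}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
It is shown that every algebraic family of rank two connections on curves with vanishing $p$-curvature is isomonodromic. No condition is imposed on the family of curves. As a consequence, the Grothendieck--Katz conjecture holds for every rank two connection on a complex curve, unless its adjoint connection is a pull-back of one defined over the algebraic numbers. Earlier this was known for generic curves. The proof uses the degenerate symplectic form whose null-leaves are the isomonodromic deformations. We regard this form as a height and evaluate it on the Frobenius descents of the connection.
\end{abstract}

\section{Introduction}

{\bf 1.} Levin and Olshanetsky \cite{LO} placed the elliptic form of the Painlev\'e VI equation in a hierarchy attached to an arbitrary curve with marked points. The phase space consists of flat connections, the times are the moduli of the curve, and the solutions are the null-leaves of a closed two-form. A basic problem about these equations is to recognize their algebraic solutions. We prove that in rank two the equations of motion are forced by an arithmetic condition which contains no time derivatives.

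Let $\partial=d/dx$, where $x$ is a coordinate on the curve. In characteristic $p$ the operator $\nabla_\partial^p$ is linear; it is the {\sl $p$-curvature} of $\nabla$. A connection in characteristic zero, or a family of them, has {\sl vanishing $p$-curvature} if a model over a finitely generated ring satisfies $\nabla_\partial^p\equiv0$ modulo all large primes $p$. The Grothendieck--Katz conjecture says that the monodromy of such a connection is finite.

\bigskip
{\bf 2. Results.} Let $B$ be a smooth connected variety over $\Qb$. Let $\cU\to B$ be the complement of disjoint sections in a smooth projective family of connected curves.

\begin{theor}\label{T1}
Let $E$ be a rank two bundle on $\cU$, with a connection along the fibers that has vanishing $p$-curvature. Then the character of the monodromy is locally constant on $B(\C)$.
\end{theor}

\begin{theor}\label{T2}
Let $E$ be a rank two connection with vanishing $p$-curvature on a smooth complex curve $U$. Then at least one of the following holds.

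i) The monodromy of $E$ is finite.

ii) On a Zariski open part of $U$, the connection $\End_0E$ on traceless endomorphisms is the pull-back of a connection on a curve $Y$, and both $Y$ and this connection are defined over $\Qb$.
\end{theor}

Thus a rank two counterexample can depend on a transcendental parameter only through a change of variable or a twist. The theorems say nothing new about a single connection defined over $\Qb$, and we do not treat higher rank.

\bigskip
{\bf 3. Earlier work.} Katz showed that vanishing $p$-curvature implies regular singularities with finite local monodromy \cite{K1}, and he proved the conjecture for Gauss--Manin connections \cite{K2}. For virtually solvable monodromy over $\Qb$ it is a theorem of the Chudnovskys, Andr\'e and Bost \cite{CC,An,Bo}. Andr\'e also showed that the conjecture over $\Qb$ would imply it over $\C$. For rigid and privileged connections see \cite{EG}. Lam and Litt \cite{LL} study the $p$-curvature of the isomonodromy equations themselves.

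The closest results are due to Shankar \cite{Sh} and to Patel, Shankar and Whang \cite{PSW}. Shankar proved that vanishing cycles have finite monodromy, and \cite{PSW} deduces the rank two conjecture on {\sl generic} curves, where every simple loop can be pinched. Theorem \ref{T1} covers all families, including those over a complete base, which have no vanishing cycles.

\bigskip
{\bf 4. Method.} Modulo $p$ the horizontal sections of $E$ form a bundle $E'_p$ on the Frobenius twist of the curve. As $p$ varies, these bundles have a Zariski closure $Z_0$ in the moduli space of bundles in characteristic zero (Section 2). Symmetric powers show that their height is small (Section 3). It follows that $Z_0$ consists of null-leaves, and that a nonzero derivative of the monodromy gives a tangent direction to $Z_0$ whose Hodge type does not depend on time (Section 4). In rank two such directions come from a fixed curve (Section 5).

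The use of a degenerate form and of volume inequalities is modelled on the theory of the Betti form for abelian schemes \cite{CGHX,DGH}. Lemma \ref{bog} is a metric version of Moriwaki's inequality \cite{Mo}. The energy inequality in Section 5 is due to Toledo \cite{To} and Kim, Wan and Zhang \cite{KWZ}.

\section{Reduction modulo $p$.}

{\bf 1. Preliminaries.} We start with a fixed curve. The lattice argument is as in \cite{Sh}.

\begin{lem}\label{const}
Let $Y$ and $S$ be smooth curves over $\Qb$, with $Y$ projective. A connection of any rank on $Y\times S$ along $Y$, with vanishing $p$-curvature, has constant character.
\end{lem}
\begin{proof}
Let $s_0$ be a point at infinity of $S$, and $|\cdot|$ the absolute value of the divisor $Y\times s_0$. A cyclic vector gives an operator $\partial^r+a_1\partial^{r-1}+\dots+a_r$. Suppose that $\max|a_i|^{1/i}>1$. After passing to a cover of $S$, this number is $|\la|$ for some $\la\in\Qb(S)$. In a rescaled basis $\nabla_\partial=\partial+\la M$, where $M$ is integral with non-nilpotent reduction. Then $\nabla_\partial^p=\la^pM^p+O(|\la|^{p-1})$ is nonzero modulo large $p$. Hence the $a_i$ are integral, and the connection extends over the generic point of $Y\times s_0$. Taking the reflexive hull, we extend it to $Y\times\bar S$. The traces of the monodromy are then holomorphic on the complete curve $\bar S$.
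\end{proof}

It suffices to prove Theorem \ref{T1} when $B$ is an affine curve $S$. We may pass to finite covers of the base and of the fibers, since eigenvalues with a constant power are constant. If all fibers have virtually solvable monodromy, then those over $S(\Qb)$ have finite monodromy. The eigenvalues then have modulus one on a dense set, and so they are constant. The same argument applies to $\det E$.

By \cite{K1} the singularities disappear on a cover. So we may assume the following. The family $\cX\to S$ is smooth and projective, of genus $g\ge2$, with a section $x_0$ and a regular semistable model $f:\bar\cX\to\bar S$. The connection $\det E$ is trivial, and the very general monodromy is Zariski dense in ${\rm SL}_2$. There is an \'etale coordinate $t$ on $S$. Put $K=\Qb(S)$ and let $X$ be the generic fiber. {\sl Until the end of Section 5 we assume that the character is not constant.}

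Let $G=\End_0E$. Take the Atiyah algebra of first order operators on $E$ over $\cX$ that have scalar symbol and preserve the volume form. Divide it by the operators $\nabla_v$ with $v$ vertical. We obtain an extension
\begin{equation}\label{ext}
0\to G\to W\to\cO\,\partial_t\to0 .
\end{equation}
The commutator with $\nabla_v$ is a connection on $W$. It has vanishing $p$-curvature, because $({\rm ad}\,\nabla_\partial)^p={\rm ad}\,\nabla_\partial^p$. A horizontal splitting of (\ref{ext}) on $X$ would complete $\nabla$ to a Lax pair and make the monodromy constant. So $W$ has no nonzero horizontal sections on $X$.

\bigskip
{\bf 2. Frobenius descent.} For each large $p$ choose a place of $\Qb$ over $p$, and denote reduction by the subscript $p$. Let $K_p=\bar{\mathbf F}_p(S_p)$. Let $X'_p$ be the base change of $X_p$ by the map $a\mapsto a^p$ of $K_p$, and let $F:X_p\to X'_p$ be the relative Frobenius. If $V$ is a tensor construction on $E$ or $W$, then $V_p=F^*V'_p$ by Cartier's theorem, where $V'_p$ is the sheaf of horizontal sections.

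Fix a nonprincipal ultrafilter on the primes, and let $K^*$ be the ultraproduct of the fields $K_p$. We embed $K$ in $K^*$ by $a\mapsto(a^p\bmod p)_p$. The derivations $\partial_t$ of the $K_p$ give a derivation $\delta$ of $K^*$ that kills this copy of $K$.

The degrees of subbundles of $V'_p$ are bounded above. So the $V'_p$ are given by points of a single Quot scheme of finite type, and they define a bundle $V^*$ on $X\otimes_KK^*$. A constructible property, such as stability or the dimension of cohomology, holds for $V^*$ exactly when it holds for almost all $V'_p$ in the sense of the ultrafilter.

Let $\cN\to S$ be the moduli space of stable ${\rm SL}_2$ bundles on the fibers. Let $\cN^\circ$ be the open part where $H^0(\Sym^{12}E)=0$. Every proper closed subgroup of ${\rm SU}(2)$ has an invariant of degree 12. Hence on $\cN^\circ$ the Narasimhan--Seshadri representation $\rho$ has dense image, and the adjoint bundle is stable. We write $G$ for the adjoint bundle at any point of $\cN^\circ$. The vertical tangent bundle is $\mathbb T=H^1(G)$.

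\begin{lem}\label{desc}
The bundle $E^*$ defines a point $z_0\in\cN^\circ(K^*)$. The class $\al\in\mathbb T$ of the extension $W^*$ is nonzero and, up to sign, equals $\delta(z_0)$.
\end{lem}
\begin{proof}
A line subbundle of $E'_p$ of degree $\ge0$, over $\bar K_p$, gives a $\nabla$-invariant line subbundle of $E_p$ of degree $\ge0$. Such subbundles are parametrized by a scheme of finite type that is empty in characteristic zero. So $E'_p$ is stable for large $p$. Neither $\Sym^{12}E$ nor $W$ has a nonzero global horizontal section, and this persists modulo large $p$. Thus $z_0\in\cN^\circ$ and $\al\ne0$.

A local horizontal section of $W_p$ preserves $E'_p$. It acts there as a first order operator whose symbol is a multiple of the derivation $\partial_t$ of $X'_p$ that kills $p$-th powers. So $W'_p$ is the Atiyah extension of $E'_p$ along this derivation. Its class is the derivative of the moduli point.
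\end{proof}

Let $\tilde{\mathbb T}=H^1(G(-x_0))$, which is an extension of $\mathbb T$ by $G_{x_0}$. A point of $\Pp(\tilde{\mathbb T})$ is a pair $(W,L)$, where $W$ is an extension of $\cO$ by $G$ and $L\subset W_{x_0}$ is a line complementary to $G_{x_0}$.

Choose a rational frame of the original connection $W$ that is a frame at $x_0\in X$, is adapted to (\ref{ext}), and has horizontal determinant. The fibers of $W'_p$ and $W_p$ at $x_0$ coincide. Let $L_p$ be spanned by $(\la_{1p},\la_{2p},\la_{3p},1)$ with $\la_{ip}\in\bar{\mathbf F}_p$. The ultraproduct of the $\bar{\mathbf F}_p$ is uncountable. So we can choose the three elements $(\la_{ip})_p$ algebraically independent over a finitely generated field of definition of $E^*$, $W^*$ and the frame at $x_0$. This gives $z\in\Pp(\tilde{\mathbb T})(K^*)$. Let
$$Z_0\subset\cN,\qquad Z_1\subset\Pp(\mathbb T),\qquad Z\subset\Pp(\tilde{\mathbb T})$$
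be the closures over $\Qb$ of $z_0$, $[\al]$ and $z$. They are irreducible and dominate $S$. By construction $Z$ is the closure of the full preimage of $Z_1$. By Lemma \ref{desc}, the general direction in $Z_1$ is tangent to $Z_0$.

\bigskip
{\bf 3. Sections with small poles.} Fix a very ample effective divisor $A$ on $\bar\cX$ that does not contain $x_0$, such that $R^1f_*\cO(A)=0$ and $f_*\cO(A)$ is globally generated. Let $x$ be a rational function that is a coordinate at $x_0\in X$. Put $H={\rm div}(dx)+2A$ on $X$, and use the same letter for its closure and its base changes.

\begin{lem}\label{poles}
There is an effective divisor $D\ge H$ on $\bar\cX$, not containing $x_0$, with the following property. Let $V=\Sym^jW$. For $p\ge p(j)$ the space $H^0(X'_p,V'_p(H))$ has a basis whose elements, written as rational sections of $V_p$ in the chosen frame, have poles bounded by $pD$. The divisor $D$ does not depend on $j$.
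\end{lem}
\begin{proof}
Consider the Cartier sequence
$$0\to V'_p\to F_*V_p\to F_*(V_p\otimes\Omega)\to V'_p\otimes\Omega\to0 .$$
Its last map sends $v\,dx$ to $-\nabla_\partial^{p-1}(v)\,dx'$, where $x'$ is the function on $X'_p$ corresponding to $x$. Twist the sequence by $2A$. For large $p$ we have $H^1(V_p(2pA))=0$. So $H^0(X_p,V_p\otimes\Omega(2pA))$ maps onto $H^0(X'_p,V'_p(H))$.

Choose an effective $D_0$, not containing $x_0$, that bounds $A$, $H$, the poles of the vector field $\partial$ and those of the connection matrix of $W$. Require also that the frame and $dx$ be regular and nondegenerate outside $D_0$, and that $D_0$ contain the fibers over $\bar S\setminus S$. The connection matrix of $V$ is linear in that of $W$, so its poles are bounded by $D_0$ too. Thus $\nabla_\partial$ raises a pole bound $kD_0$ at most to $(k+2)D_0$.

Extend $V\otimes\Omega$ to a torsion free sheaf on $\bar\cX$. Since $A$ is ample, for $p\ge p(j)$ the space $H^0(X_p,V_p\otimes\Omega(2pA))$ is spanned by global sections on $\bar\cX_p$. Their coordinates have poles bounded by $3pD_0$. We can take $D=5D_0$.
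\end{proof}

We encode such a basis by two projective points. Let $C\to\bar S$ be a finite map of degree $d$ from a smooth projective curve. Let $V$ be a bundle of rank $r$ with trivial determinant on the base change of $X$ to the function field of $C$. Let $s_1,\dots,s_N$ be a basis of $H^0(V(H))$, and fix a basis of $V_{x_0}$.

The $r\times r$ minors of the $s_i$ span a line subbundle $P$ in the pull-back to $C$ of a direct sum of copies of $f_*\cO(rD)$. Put $h(P)=-\deg P$. The values $s_i(x_0)$ form a matrix $M$. Let $h(M)$ be the degree of the map $C\to\Pp^{rN-1}$ that it defines.

Now take for $C\to\bar S$ the Frobenius of $\bar S_p$, so that $d=p$. Use the basis of Lemma \ref{poles}. At $x_0$ use monomials in a basis of $W_{x_0}$ that contains a generator of $L_p$ and differs from our frame by a constant matrix. Then
\begin{equation}\label{small}
h(P)\le0,\qquad h(M)\le p\,(D\cdot x_0).
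\end{equation}
The second bound is clear. For the first, note that a minor is a rational function on $\bar\cX_p\times_{\bar S_p}C$. This surface is normal because the model is semistable. The pull-back of the minor to $\bar\cX_p$ has poles bounded by $rpD$. So the minor is a global section of the base change of $\cO(rD)$, and $P$ has a nonzero section.

\section{The symplectic form and heights.}

{\bf 1. The form.} Consider a holomorphic family $V$ of bundles on complex curves, with a parabolic structure at $x_0$. Our weights will be rational, lie in $[-1,1]$, and differ by less than $1$. Suppose that $V$ carries a smooth family of flat unitary structures in the sense of Mehta and Seshadri \cite{MS}.

On a cover of some degree $m$, suitably ramified along $x_0$, it becomes an ordinary bundle $V_1$ with a metric $h$ that is flat on the fibers. Define a form on the base by
$$\om_V=-\frac1m\int_{\rm fiber}\ch_2(V_1,h).$$
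Only the mixed components of the curvature contribute, and they are the harmonic representatives of the derivatives of the unitary monodromy. So $\om_V$ is a closed semipositive $(1,1)$-form. It is the pull-back of the Atiyah--Bott--Goldman form by the monodromy map.

Let $\tilde S$ be the universal cover of $S$, let $\Sigma$ be the topological fiber, and let $R$ be the space of irreducible ${\rm SU}(2)$ characters of $\Sigma$. The pull-back of $\cN$ to $\tilde S$ is real analytically $\tilde S\times R$. The null-leaves of $\om=\om_G$ are the holomorphic curves $\tilde S\times\{\rho\}$.

\begin{lem}\label{bog}
Suppose that the base is a Zariski open part of a projective curve $C$. Let $\bar V$ be any extension of $V$ to a vector bundle on a smooth projective model $\cY\to C$ of the family. Extend the flag to subbundles along $x_0$. Then
\begin{equation}\label{I}
\int_C\om_V\le-\ch_2(\bar V)-\sum_ww\deg\gr_w-\frac12\sum_ww^2\rk(\gr_w)\,(x_0\cdot x_0),
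\end{equation}
where $\gr_w$ is the graded piece of $\bar V|_{x_0}$ of weight $w$.
\end{lem}
\begin{proof}
The right side is minus the second parabolic Chern character. A Kawamata cover reduces the statement to ordinary bundles \cite{Bi}. Choose a smooth metric $h_0$ on $\bar V$, and let $\vartheta$ be the fiber integral of $-\ch_2(\bar V,h_0)$. It is an integrable form on $C$. The Bott--Chern formula gives $\om_V=\vartheta+dd^c\varphi$, where $\varphi$ is the fiberwise Donaldson functional of $h$ relative to $h_0$. Flat metrics minimize this functional \cite{Do}, so $\varphi\le0$.

Near a missing point, add to $\varphi$ a local potential of the positive part of $\vartheta$. The sum is subharmonic and bounded above, so it extends with a nonnegative mass at the point. Therefore $\int_C\om_V\le\int_C\vartheta$.
\end{proof}

{\bf 2. A bound linear in the rank.}

\begin{predl}\label{height}
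Let $C,d,V,r,P,M$ be as in Section 2, now over $\C$. Assume that $V$ is semistable and has a parabolic unitary structure as above, and that the basis of $V_{x_0}$ is adapted to the flag. Then
\begin{equation}\label{hb}
\int_C\om_V\le C_1r\,(d+h(M))+C_2\,h(P).
\end{equation}
The constants $C_1,C_2>0$ depend only on $\bar\cX,x_0,A,H,D$.
\end{predl}
\begin{proof}
Let $q:\cY\to C$ be the minimal resolution of $\bar\cX\times_{\bar S}C$. This surface has only singularities of type $A$. So $K_{\cY/C}$ is pulled back from $\bar\cX$, and $R^1q_*\cO(A)=0$.

By semistability the $s_i$ generate $V(H)$ on the generic fiber. Let $\cV$ be the double dual of the sheaf that they generate on $\cY$. It is a vector bundle, generated by the $s_i$ outside a finite set. Hence $c_1(\cV)$ is nef. The minors give a nonzero map $\det\cV\to\cO(rD)\otimes P^{-1}$. Thus
$$0\le b:=c_1(\cV)\cdot A\le rd\,(D\cdot A)+h(P)\deg(A|_X).$$
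The product of $c_1(\cV)$ with any fixed divisor from $\bar\cX$ is $O(b)$.

We have $R^1q_*\cV(A)=0$, because $\cO(A)^N\to\cV(A)$ has finite cokernel. On the generic fiber $H^1(V(H-A))=0$. Castelnuovo's lemma then shows that $H^0(V(H))\otimes H^0(\cO(A))$ maps onto $H^0(V(H+A))$. So $q_*\cV(A)$ is generically generated by global sections, and Riemann--Roch gives
$$0\le\deg q_*\cV(A)=\ch_2(\cV(A))-\tfrac12c_1(\cV(A))\cdot K_{\cY/C}+rd\deg Rf_*\cO .$$
For $\bar V=\cV(-H)$ this yields $-\ch_2(\bar V)\le O(rd+b)$.

Let $L_i\subset\cV|_{x_0}$ be a step of the flag. The image of $\cO^N$ in $\cV|_{x_0}$ has degree $\ge0$. Its image modulo $L_i$ is given by some rows of $M$, so it has degree $\le rh(M)$. Hence $\deg L_i\ge-rh(M)$. Summation by parts now bounds the second term of (\ref{I}) from above by $rh(M)+O(rd+b)$. The third term is $O(rd)$. It remains to insert the bound for $b$.
\end{proof}

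\section{Null-leaves.}

A vector $\al\in H^1(X_s,G)$ corresponds to a class $a\in H^1(\Sigma,\Ad\rho\otimes\C)$ of type $(0,1)$ on $X_s$. Call $\al$ {\sl flat} if $a$ remains of type $(0,1)$ when $\rho$ is fixed and $s$ runs over $\tilde S$. This section proves the following statement.

\begin{predl}\label{flat}
The variety $Z_0$ is a union of null-leaves of $\om$. The directions in a dense open subset of $Z_1$ are flat.
\end{predl}

{\bf 1. A small coupling constant.} Let $0<\nu\le1/5$ be rational. For $(W,L)\in\Pp(\tilde{\mathbb T})$ give $L$ the weight $3\nu$ and $W_{x_0}/L$ the weight $-\nu$. The corresponding residue lies in the minimal orbit, as for the Calogero system.

This parabolic bundle is stable. Indeed, subbundles of negative degree have negative parabolic degree. The only proper subbundles of degree zero are $G$ and, if $W$ splits, $\cO$. Neither contains $L$. We therefore get a smooth form $\om_\nu=\om_W$ on $\Pp(\tilde{\mathbb T})$ over $\cN^\circ$. Put
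$$n=\dim Z,\qquad e=\dim Z-\dim Z_0 .$$

\begin{lem}\label{expand}
If Proposition \ref{flat} is false, then $\int_Z\om_\nu^n\ge c\nu^{e+1}$ for some $c>0$ and all small $\nu$.
\end{lem}
\begin{proof}
Write $W=G\oplus\cO$ with the operator $\bar\partial+\al$, where $\al$ is harmonic, and write $L=\C(v,1)$. Then $(\al,v)$ are smooth linear coordinates on $\tilde{\mathbb T}$. Put $\nu=\ve^2$. We first find the unitary representation at the point $[\al:v/\ve]$, for $\al\ne0$ and small $\ve$.

Let $\rho_0=\Ad\rho\oplus1$. Its invariants in $\mathfrak u=\mathfrak{su}(4)$ form a line $\mathfrak u_0$. For a representation of $\pi_1(\Sigma\setminus x_0)$ near $\rho_0$, let $\Lambda\in\mathfrak u$ be the logarithm of the monodromy at $x_0$. Take a slice to the conjugacy orbit that is invariant under the stabilizer. It has coordinates $\xi\in H^1(\Sigma,\mathfrak u)$ and $\mu$, the component of $\Lambda$ orthogonal to $\mathfrak u_0$. The remaining component of $\Lambda$ is given by the cup square of $\xi$, up to $O(|\xi|^3+|\xi||\mu|+|\mu|^2)$.

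Extend the flat bundle across $x_0$ with residue $-\Lambda/2\pi i$. Kuranishi's normal form identifies the result with $G\oplus\cO$ with the operator $\bar\partial+\kappa$, where $\kappa$ is harmonic and
$$\kappa=\xi^{0,1}+O(|\xi|^2+|\mu|).$$
The identification is the identity at the origin and is smooth in all parameters, including $s$ and $\rho$. Thus $(\kappa,\mu)$ are also coordinates on the slice.

Take as unknowns a number $\la>0$ and a line $L'\subset\C^4$, with orthogonal projector $\pi_{L'}$. We require that
$$\kappa=\ve\la\al,\qquad\Lambda=-2\pi i\ve^2(4\pi_{L'}-1),$$
and that $L'$ correspond to $\C(\la v,1)$. The condition on $\Lambda$ fixes $\mu$ and leaves one real equation, which we divide by $\ve^2$. At $\ve=0$ the system becomes
$$L'=\C(\la v,1),\qquad\la^2\|\al\|^2=\frac4{1+\la^2|v|^2}-1,\qquad\text{where }\ \|\al\|^2=\frac i{2\pi}\int\al^*\wedge\al .$$
The cup square is computed here by applying Stokes' formula to the last diagonal entry of the curvature. This system has a unique nondegenerate solution. The implicit function theorem gives a representation $\rho_\ve$ and a line $L'_\ve$, smooth in $(\ve,s,\rho,\al,v)$. The derivative of $\rho_\ve$ at $\ve=0$ is an off-diagonal cocycle of class $\la(a-a^*)$.

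Near $\rho_0$ the relative character varieties are reductions of Jeffrey's extended moduli space \cite{Je}. This gives
$$\om_\nu=\rho_\ve^*\varpi+\ve^2(L'_\ve)^*\om_{FS}.$$
Here $\om_{FS}$ is a nonzero multiple of the Fubini--Study form. The form $\varpi$ is smooth and invariant under conjugation, and it equals the cup product on cocycles of the closed surface. Conjugation by ${\rm diag}(1,1,1,-1)$ shows that there is no term linear in $\ve$. So, in the coordinates $([\al],v)$ on $Z$,
\begin{equation}\label{exp}
\om_\nu=\om+\ve^2\om^{(2)}+O(\ve^3).
\end{equation}

We compute $\om^{(2)}$ at $v=0$ on the kernel of $\om$, that is, on the vectors with $d\rho=0$. It is the direct sum of a nondegenerate form in $dv$ and the pull-back of the cup product by $a/\|a\|$, up to a constant. Along the kernel, $H^1(\Sigma,\Ad\rho\otimes\C)$ is a constant space. Its cup product Hermitian form has opposite signs on the orthogonal subspaces $H^{1,0}$ and $H^{0,1}$. If $\al$ is a local holomorphic lift of $[\al]$, then $\partial a\in H^{0,1}$ and $\bar\partial a\in H^{1,0}$. So the second summand is a nonzero multiple of the Hermitian form
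\begin{equation}\label{herm}
\|\partial a\bmod\C a\|^2+\|\bar\partial a\|^2 .
\end{equation}

Consider the dense open part of $Z_1$ where $Z_1\to Z_0\to S$ are submersions of manifolds and $\om$ has locally constant rank. The form (\ref{herm}) is positive on those vectors of the kernel that are vertical over $S$.

Suppose that it is degenerate at every point of this open part. Then each vector field on $S$ has a unique smooth lift to it along which $\rho$ and the line $\C a$ are constant. So $a$ has type $(0,1)$ for $s$ in an open set, and by analyticity for all $s\in\tilde S$. Also, the analytic foliation by null-leaves is tangent to a dense open part of $Z_0$, and so it preserves $Z_0$. This is Proposition \ref{flat}.

Otherwise $\om^{(2)}$ is nondegenerate on $\ker\om$ near some point with $v=0$. This kernel has complex dimension at most $e+1$ on $Z$, and the claim follows from (\ref{exp}).
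\end{proof}

{\bf 2. From volume to curves.}

\begin{lem}\label{curves}
Suppose that Proposition \ref{flat} is false. Then there is $c>0$ such that the following holds for all small $\nu$. Let $Y$ be a smooth projective variety over $\bar S$ with a dominant rational map to $Z$. Among the complete intersection curves of given very ample divisors on $Y$, a set of positive measure satisfies
$$\int_C\om_\nu\ge c\nu\deg(C\to\bar S).$$
\end{lem}
\begin{proof}
Fix a smooth projective model $\bar Z$ that maps to a projective closure of $Z$. We may assume that it maps to $\bar S\times(\Pp^1)^{\dim Z_0-1}$ through a generically finite rational map from $Z_0$. Choose bases of $H^0(W(H))$ and of $W_{x_0}$, the latter adapted to $L$, over the function field of $Z$. We may assume that $P$ and $M$ are morphisms on $\bar Z$.

Proposition \ref{height} and Crofton's formula bound the mass of $\om_\nu$ uniformly in $\nu$. By the Skoda--El Mir theorem, its extension by zero is a closed positive current $T$. The class of $T$ stays in a bounded set. It is a real divisor class, because on a Zariski open set it is the direct image of a Chern class.

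On a line in a fiber of $\Pp(\tilde{\mathbb T})$, the bundle $W$ is an extension of $\cO(-1)$ by $G$. So (\ref{I}) gives $\int\om_\nu\le3\nu$ on this line. Thus the class of $T$ has volume $O(\nu^e)$ on a general fiber over $Z_0$.

Let $\Phi$ be a general fiber of a map from an $n$-dimensional projective variety to a curve, and let $T$ be a pseudoeffective class. Let $\epsilon(T)$ be the largest $\epsilon$ for which $T-\epsilon\Phi$ is pseudoeffective. Filtering sections by their order along $\Phi$ gives
\begin{equation}\label{siu}
\vol(T)\le n\,\epsilon(T)\vol(T|_\Phi).
\end{equation}
Apply this successively to the maps to $\Pp^1$; their thresholds are bounded. For the general fiber $\Phi$ of $\bar Z\to\bar S$ we get $\vol(T|_\Phi)=O(\nu^e)$.

Let $T'$ be the extension by zero on any higher smooth model $\bar Z'$. It is obtained from the pull-back of $T$ by subtracting an effective divisor. So $\vol(T'|_\Phi)$ obeys the same bound. By \cite{Bou}, the volume of a class is at least the integral of the top power of the absolutely continuous part of any positive current in it. Lemma \ref{expand} and (\ref{siu}) now show that $T'-c\nu\Phi$ is pseudoeffective, with $c$ independent of $\nu$ and $\bar Z'$.

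Only finitely many divisors of $Y$ lie outside the open set on which we pull back $\om_\nu$. The valuation of each restricts to a trivial or a divisorial valuation of $\C(Z)$. Choose $\bar Z'$ on which these divisorial valuations are realized by divisors. Since $T'$ has no mass on divisors, neither has its pull-back to $Y$. This pull-back is therefore the extension by zero of $\om_\nu$ on $Y$, and its class minus $c\nu\Phi$ is pseudoeffective. Crofton's formula finishes the proof.
\end{proof}

{\bf 3. Proof of Proposition \ref{flat}.} Suppose that it is false. Take $j$ large and put
$$\nu=\frac1{5j},\qquad V=\Sym^jW,\qquad r=\rk V=\binom{j+3}3 .$$
The parabolic flag of $V$ is $L^i\cdot\Sym^{j-i}W_{x_0}$, with weights between $-1/5$ and $3/5$. The Dynkin index of $\Sym^j\C^4$ gives
$$\om_V=\frac{rj(j+4)}{20}\,\om_\nu .$$

Let $y_p$ consist of the points $P,M$ of Section 2, taken both for $V$ and for $W$. It is a $K_p$-point of a fixed product of projective bundles over $\bar S$. Let $y$ be the resulting $K^*$-point and $Y_0$ its closure over $\Qb$.

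The point $y$ determines the pair $(W^*,L)$, hence $G^*$, and $G^*$ determines $E^*$ up to finitely many choices. So $z$ is algebraic over $K(y)$. By the Nullstellensatz, there is a finite extension of $K(y)$ over which $z$ is defined and $P,M$ come from bases of $H^0(V(H))$ and $V_{x_0}$ as in Proposition \ref{height}. Let $Y$ be any smooth projective complex model of this field that maps to $Y_0$. It dominates $Z$.

On $Y$ the numbers $d$, $h(P)$, $h(M)$ are degrees of line bundles pulled back from $Y_0$. By Lemma \ref{curves} and (\ref{hb}), every complete intersection class on every such model satisfies
\begin{equation}\label{final}
\frac{c\,r(j+4)}{100}\,d\le C_1r\,(d+h(M))+C_2\,h(P).
\end{equation}
A divisor class that is nonnegative on all such curves is pseudoeffective \cite{BDPP}. We may take the constants rational. Then the difference of the two sides, plus any positive rational multiple of an ample class on $Y_0$, has an effective multiple defined over $\Qb$.

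Reduce this divisor modulo $p$. Since $y$ is the generic point of $Y_0$, almost no $y_p$ lies on it. So it has nonnegative degree on the curve $\bar S_p$ defined by $y_p$. By (\ref{small}), the ample class has degree $O(p)$ on this curve. Divide by $p$, use (\ref{small}) again, and let the ample multiple tend to zero. We obtain
$$c\,(j+4)/100\le C_1(1+D\cdot x_0).$$
None of the constants depends on $j$, so this is false for large $j$. \qed

\section{Flat directions.}

{\bf 1. The energy.} Let $\rho$ be an irreducible ${\rm SL}_2(\C)$ representation of $\pi_1(\Sigma)$. It defines a flat bundle on the family $\cX_{\tilde S}$. Give this bundle the metric of determinant one that is harmonic on each fiber. The metric depends smoothly on $s$ and $\rho$. Write the flat connection as $d_h+\theta+\theta^*$, where $d_h$ is unitary and $\theta$ is a $(1,0)$-form on the total space. The energy is
$$\cE(s,\rho)=\int_{X_s}i\tr\theta\wedge\theta^* .$$
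It is invariant under the diagonal action of $\Gamma=\pi_1(S)$.

\begin{lem}\label{energy}
Consider a finite $\Gamma$-invariant measure on the space of irreducible characters. For almost every $\rho$ we have $\theta\wedge\theta=0$, and $\bar\partial_h\theta$ is a multiple of $ds\wedge d\bar s$.
\end{lem}
\begin{proof}
Put $\Theta=\bar\partial_h\theta$ and let $z$ be a coordinate on the fiber. Harmonicity means $\Theta_{z\bar z}=0$. Flatness gives $\partial_h\theta=0$ and $\Theta=-\partial_h\theta^*$, and it shows that the curvature of $d_h$ is $-(\theta+\theta^*)^2$. Differentiating $\tr\theta\wedge\theta^*$ once and twice, we find
$$|\cE_s|^2\le\cE\,\|\Theta_{z\bar s}\|^2,\qquad\cE_{s\bar s}=2\|\Theta_{z\bar s}\|^2+2\|[\theta_z,\theta_s]\|^2 ,$$
with $L^2$ norms on the fiber. If $\rho$ is unitary, then $\theta=0$. Otherwise $\cE>0$ and $\cE\cE_{s\bar s}\ge2|\cE_s|^2$, so $-1/\cE$ is subharmonic in $s$.

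For rational $k>0$, integrate $\max(-1/\cE,-k)$ over $\rho$. The result is a bounded subharmonic function on the algebraic curve $S$, hence a constant. So for almost every $\rho$ the integrand is harmonic in $s$ for all $k$. This forces $\cE$ to be constant in $s$. The formula for $\cE_{s\bar s}$ gives the claim.
\end{proof}

By Proposition \ref{flat}, the pull-back of $Z_0$ to $\tilde S$ is $\tilde S\times R_0$, where $R_0\subset R$ is $\Gamma$-invariant. The symplectic volume of $R_0$ is finite. Indeed, $\om$ has finite mass on $Z_0$ by Proposition \ref{height} for $V=G$, and we can apply \cite{Bou} on almost every fiber.

\begin{lem}\label{form}
For almost every $\rho\in R_0$ there is a closed holomorphic one-form $\eta$ on $\cX_{\tilde S}$ with values in $\Ad\rho\otimes\C$, nonzero on every fiber, such that $\eta\wedge\eta=0$.
\end{lem}
\begin{proof}
Let $J_s$ be the complex structure on $R$ given by $X_s$. At a smooth point of $R_0$ put
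$$\cF_\rho=\{u\in T_\rho R_0:\ J_su\text{ does not depend on }s\in\tilde S\}.$$
The directions of $Z_1$ are tangent to $Z_0$ and flat. So $\cF$ is a nonzero analytic subbundle on an invariant open set of full measure. It has a complex structure $J$ and a metric $\om(u,Ju)$, and both are $\Gamma$-invariant. Hence its unit sphere bundle carries a finite invariant measure.

For a unit vector $u\in\cF_\rho$, let $\rho_t$ be the sub-Riemannian geodesic of $\cF$ with initial covector $\om(\cdot,Ju)$. It is an analytic arc with velocity $u$, and it depends equivariantly on $u$. Continue it to imaginary time in the manifold of irreducible complex characters. We get $\rho_{it}$ for $0\le t<t(u)$, where the maximal time $t(u)>0$ is measurable and invariant.

For each rational $t>0$, the map $u\mapsto\rho_{it}$ on the set $\{t(u)>t\}$ gives a finite invariant measure. So for almost every $u$, the conclusion of Lemma \ref{energy} holds for $\rho_{it}$ at all small rational $t$. Its form $\theta$ vanishes at $t=0$. Write $\theta=t\eta+O(t^2)$.

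Then $\eta\wedge\eta=0$, and $\eta+\eta^*$ represents the nonzero class $iu$ on each fiber. Also $d\eta=\beta\,ds\wedge d\bar s$ for a section $\beta$ of $\Ad\rho\otimes\C$. Since $d^2\eta=0$, this section is parallel along the fibers. It vanishes because $\rho$ is irreducible.
\end{proof}

{\bf 2. Factorization.}

\begin{lem}\label{factor}
Let $\rho$ have dense image in ${\rm SU}(2)$ and admit a form $\eta$ as in Lemma \ref{form}. Then there are a finite unramified cover $\Sigma_1\to\Sigma$ and a fixed projective curve $Y_1$ of genus $\ge2$ with the following property. For all $s$ in a disc, $\Ad\rho$ on the corresponding cover $X_{1,s}$ is the pull-back of a local system by a nonconstant holomorphic map $X_{1,s}\to Y_1$.
\end{lem}
\begin{proof}
On the universal cover write $\eta=d\gamma$, where $\gamma$ is a holomorphic map to $\mathfrak{sl}_2\cong\C^3$. Commuting elements of $\mathfrak{sl}_2$ are proportional, so $\gamma$ has rank one. Thus $\gamma$ locally parametrizes a curve in $\C^3$. This curve is not planar, since $\Ad\rho$ is irreducible. Let $\mathbb F$ be the field of meromorphic functions $\phi$ on $\cX_{\tilde S}$ with $d\phi\wedge\eta=0$.

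We claim that $\mathbb F\ne\C$. Define the affine arc length $\sigma$ of the curve by $d\sigma^6=\det(\gamma_z,\gamma_{zz},\gamma_{zzz})\,dz^6$, and take derivatives with respect to $\sigma$. The sixth powers of the Killing products $\langle\gamma^{(k)},\gamma^{(l)}\rangle$, $k,l\ge1$, belong to $\mathbb F$. Suppose that all of them are constant, and put $\Psi=(\gamma',\gamma'',\gamma''')$. Then $\Psi^{-1}\Psi'$ is constant, and $\Psi'\Psi^{-1}$ is a nonzero constant element of $\mathfrak{so}_3$. It is determined by the curve up to a sixth root of unity, so its line is invariant under $\rho$. This contradicts the density of $\rho$.

Now use a nonconstant $\phi\in\mathbb F$ as the parameter instead of $\sigma$. The entries of $\Psi^{-1}d\Psi/d\phi$ lie in $\mathbb F$. A polynomial relation between these entries and $\phi$ that holds on one general fiber holds identically, because the fiber is generically transverse to the level curves of $\gamma$. So they generate the function field of a fixed curve $Y$. On all fibers over some disc, $\Ad\rho$ is the pull-back of a fixed meromorphic connection on $Y$.

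The local monodromies of this connection are finite, and its monodromy group contains the image of $\Ad\rho$ with finite index. By Selberg's lemma this image has a torsion free subgroup of finite index. The subgroup defines covers $Y_1\to Y$ and $\Sigma_1\to\Sigma$. The local system has no singularities on the complete curve $Y_1$. Its monodromy is not abelian, so $Y_1$ has genus $\ge2$.
\end{proof}

{\bf 3. Proof of Theorem \ref{T1}.} We use the following consequence of de Franchis' finiteness theorem. A nonconstant map from a curve over an algebraically closed field $k\subset\C$ to a hyperbolic curve or orbifold curve is defined over $k$, together with its target.

Choose $\rho\in R_0$ outside the exceptional set of Lemma \ref{form}, such that almost all points of its leaf are generic points of $Z_0$ over $\Qb$. Apply Lemma \ref{factor}. Taking $s$ algebraic, we see that $Y_1$ is defined over $\Qb$. Taking $(s,\rho)$ generic, we obtain an \'etale cover $X_1\to X$ and a nonconstant map $\psi:X_1\to Y_1$, both over $\bar K$. Over the algebraic closure of $K^*$, the bundle $G^*|_{X_1}$ is a pull-back by $\psi$.

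Hence for almost all $p$ the bundle $G'_p$ on the Frobenius twist of $X_1$ is a pull-back from the twist of $Y_1$, over $\bar K_p$. Apply $F^*$. The {\sl connection} $(\End_0E)_p$ on $X_1$ is then the pull-back of a connection on $Y_1$. The underlying bundles on $Y_1$ form a bounded family, since their pull-back is fixed. So this is a constructible condition, and it holds for infinitely many $p$. It therefore holds in characteristic zero.

Thus, after a finite cover of $S$, the connection $\End_0E|_{X_1}$ is the pull-back of a connection on $Y_1\times S$. The latter also has vanishing $p$-curvature, so its character is constant by Lemma \ref{const}. Then the eigenvalues of the monodromy of $E$ are constant, contrary to our assumption. \qed

\section{The $p$-curvature conjecture.}

{\bf 1. Abelian schemes.} The next lemma is a known consequence of Katz's method (compare \cite{An}). We include the argument.

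\begin{lem}\label{ab}
Let $E$ be an irreducible direct summand of the Gauss--Manin connection $H^1_{dR}$ of an abelian scheme over a complex curve. If $E$ has vanishing $p$-curvature, then its monodromy is finite.
\end{lem}
\begin{proof}
The center of the endomorphism algebra of the rational local system $H^1$ has Hodge type $(0,0)$. So it acts on the abelian scheme up to isogeny. Passing to a factor, we may assume that it is a number field $k$. Then $H^1_{dR}=\bigoplus H_\sigma$ over the embeddings $\sigma$ of $k$, and some $H_{\sigma_0}$ is a sum of copies of $E$.

By \cite[Theorem 3.2]{K2}, the map induced by the $p$-curvature on the graded pieces of the conjugate filtration is, up to sign, the Frobenius pull-back of the Kodaira--Spencer map. This identification respects endomorphisms. So the Kodaira--Spencer map of $H_\sigma$ vanishes at each large prime whose Frobenius takes $\sigma$ to $\sigma_0$. By Chebotarev's theorem there are infinitely many such primes for each $\sigma$. Hence the Kodaira--Spencer map is zero, and the monodromy is finite.
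\end{proof}

{\bf 2. Proof of Theorem \ref{T2}.} Spread $(U,E)$ out to a family $\cU\to B$ over $\Qb$. By Theorem \ref{T1} the character is constant. Suppose first that the monodromy is virtually solvable. Then it is finite on all fibers over $B(\Qb)$. These fibers have the same character, hence the same kernel. By continuity this kernel acts trivially on every fiber, and i) holds.

Otherwise we shrink $U$ and twist by a character of finite order, so that the determinant is trivial and the monodromy is Zariski dense in ${\rm SL}_2$. Locally on $B$ there is a fundamental matrix of determinant one with a prescribed constant monodromy, and it is unique up to sign. So the monodromy extends to a representation $\pi_1(\cU)\to{\rm SL}_2(\C)$.

We now use the theorem of Corlette and Simpson \cite{CS}, as completed by Loray, Pereira and Touzet \cite{LPT}. For a Zariski dense ${\rm SL}_2(\C)$ representation of the fundamental group of a smooth quasi-projective variety there are two possibilities. Either, on a finite cover, it is a summand in the $H^1$ of an abelian scheme, or its projectivization factors through a morphism to an orbifold curve $Y$.

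Lemma \ref{ab} excludes the first case. In the second case $Y$ is hyperbolic and the morphism is nonconstant on the fibers. Restrict it to a fiber $U_b$ with $b\in B(\Qb)$. By de Franchis, $Y$ and the map $U_b\to Y$ are defined over $\Qb$. On an open part of $Y$, the adjoint local system defines a regular singular connection. This connection is a direct summand of the direct image of $\End_0E_b$, so it has a model over $\Qb$. Its pull-back to $U$ is $\End_0E$, which gives ii). \qed

\bigskip
{\bf 3. Genus zero and genus one.} Call $E$ {\sl primitive} if $\End_0E$ is not a pull-back by a map of curves of degree $\ge2$. By Theorem \ref{T2}, the conjecture holds for a primitive $E$ unless the curve, marked at the points with non-scalar local monodromy, is defined over $\Qb$.

\medskip
{\bf Example 1.} The conjecture holds for every primitive second order Fuchsian equation on $\Pp^1$ for which some cross-ratio of these marked points is transcendental. The points may satisfy any algebraic relations; they may be $0,1,\infty,t,t^2,\dots,t^n$ with $t$ transcendental.

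\medskip
{\bf Example 2.} It holds for every primitive rank two connection on an elliptic curve with transcendental $j$-invariant, wherever its poles are. Also, an algebraic family of the ${\rm SL}_2$ Lax connections of \cite{LO}, with any number of marked points and with vanishing $p$-curvature, has constant character. For irreducible monodromy this is the condition expressed by the elliptic Schlesinger equations, and for one marked point by the Painlev\'e--Calogero equation.

{\small
\begin{thebibliography}{99}
\bibitem{An} Y.~Andr\'e, Sur la conjecture des $p$-courbures de Grothendieck--Katz et un probl\`eme de Dwork, in {\em Geometric Aspects of Dwork Theory}, de Gruyter (2004), 55--112.
\bibitem{Bi} I.~Biswas, Chern classes for parabolic bundles, J. Math. Kyoto Univ. {\bf 37} (1997).
\bibitem{Bo} J.-B.~Bost, Algebraic leaves of algebraic foliations over number fields, Publ. Math. IH\'ES {\bf 93} (2001).
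\bibitem{Bou} S.~Boucksom, On the volume of a line bundle, Internat. J. Math. {\bf 13} (2002).
\bibitem{BDPP} S.~Boucksom, J.-P.~Demailly, M.~P\u aun, T.~Peternell, The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension, J. Algebraic Geom. {\bf 22} (2013).
\bibitem{CGHX} S.~Cantat, Z.~Gao, P.~Habegger, J.~Xie, The geometric Bogomolov conjecture, Duke Math. J. {\bf 170} (2021).
\bibitem{CC} D.V.~Chudnovsky, G.V.~Chudnovsky, Applications of Pad\'e approximations to the Grothendieck conjecture on linear differential equations, Lecture Notes in Math. {\bf 1135} (1985).
\bibitem{CS} K.~Corlette, C.~Simpson, On the classification of rank-two representations of quasiprojective fundamental groups, Compos. Math. {\bf 144} (2008).
\bibitem{DGH} V.~Dimitrov, Z.~Gao, P.~Habegger, Uniformity in Mordell--Lang for curves, Ann. of Math. {\bf 194} (2021).
\bibitem{Do} S.K.~Donaldson, Anti self-dual Yang--Mills connections over complex algebraic surfaces and stable vector bundles, Proc. London Math. Soc. {\bf 50} (1985).
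\bibitem{EG} H.~Esnault, M.~Groechenig, Rigid connections and $F$-isocrystals, Acta Math. {\bf 225} (2020); The Grothendieck--Katz conjecture for privileged local systems, arXiv:2606.16873.
\bibitem{Je} L.C.~Jeffrey, Extended moduli spaces of flat connections on Riemann surfaces, Math. Ann. {\bf 298} (1994).
\bibitem{K1} N.M.~Katz, Nilpotent connections and the monodromy theorem, Publ. Math. IH\'ES {\bf 39} (1970).
\bibitem{K2} N.M.~Katz, Algebraic solutions of differential equations ($p$-curvature and the Hodge filtration), Invent. Math. {\bf 18} (1972).
\bibitem{KWZ} I.~Kim, X.~Wan, G.~Zhang, Plurisuperharmonicity of reciprocal energy function on Teichm\"uller space and Weil--Petersson metric, J. Math. Pures Appl. {\bf 141} (2020).
\bibitem{LL} Y.H.J.~Lam, D.~Litt, Algebraicity and integrality of solutions to differential equations, arXiv:2501.13175; $p$-curvature and non-abelian cohomology, arXiv:2601.07933.
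\bibitem{LO} A.M.~Levin, M.A.~Olshanetsky, Painlev\'e--Calogero correspondence, preprint ITEP-TH29/97 (1997).
\bibitem{LPT} F.~Loray, J.V.~Pereira, F.~Touzet, Representations of quasi-projective groups, flat connections and transversely projective foliations, J. \'Ec. polytech. Math. {\bf 3} (2016).
\bibitem{MS} V.B.~Mehta, C.S.~Seshadri, Moduli of vector bundles on curves with parabolic structures, Math. Ann. {\bf 248} (1980).
\bibitem{Mo} A.~Moriwaki, Relative Bogomolov's inequality and the cone of positive divisors on the moduli space of stable curves, J. Amer. Math. Soc. {\bf 11} (1998).
\bibitem{PSW} A.~Patel, A.N.~Shankar, J.P.~Whang, The rank two $p$-curvature conjecture on generic curves, arXiv:1811.04538.
\bibitem{Sh} A.N.~Shankar, The $p$-curvature conjecture and monodromy about simple closed loops, arXiv:1610.05674.
\bibitem{To} D.~Toledo, Hermitian curvature and plurisubharmonicity of energy on Teichm\"uller space, Geom. Funct. Anal. {\bf 22} (2012).
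\end{thebibliography}
}
\end{document}
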